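\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sS}{\mathsf S}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ch}{ch}
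\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Integral quantum orbifold Hirzebruch--Riemann--Roch]{An integral quantum orbifold Hirzebruch--Riemann--Roch theorem in genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integral form of the Tonita--Tseng description of genus $0$ quantum K-theory of an orbifold. The comparison between the expansion at a root of unity of order $m$ and the expansion at $1$ holds integrally at every prime not dividing $m$, and this is sharp. For Calabi--Yau targets we also treat roots of unity of $p$-power order at the prime $p$. It follows that their quantum connections carry integral Frobenius structures with the $p$-adic Gamma class as constant term.
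\end{abstract}

\maketitle

\section{Introduction}

Quantum K-theory, due to Givental and Lee \cite{Lee}, attaches integers to a projective target, namely Euler characteristics of sheaves on its moduli spaces of stable maps. In genus $0$ they are collected in the $J$-function, whose coefficients are rational functions of $q$ with poles at roots of unity. Givental and Tonita \cite{GT} characterized this function by local conditions. Its expansion at $1$ lies on a twisted cohomological cone. Its expansion at a root of unity of order $m$ lies in an Adams transform of a tangent space to that cone. Tonita and Tseng \cite[Theorem 4.1]{TT} gave such a theorem for orbifolds. For manifolds, Givental extended it to the permutation-equivariant theory and to all genera \cite{G9,G10}. All these statements have complex coefficients, so they forget that the invariants are integers.

Our main result, Theorem \ref{main}, keeps the integral structure. Its first part is the characterization over $\C$, for every smooth projective Deligne--Mumford stack $\X$ and with permutation-equivariant inputs. We prove this part in full, because the statement in \cite{TT} needs a modification: the cohomological theory which occurs is that of the inertia stack $I\X$ (Remark \ref{compare}). The second part says that the condition at a root of unity of order $m$ is an equality of integral lattices at every prime $p\nmid m$. This includes primes dividing the orders of the isotropy groups. For $p\mid m$ the equality fails already for the point.

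This leaves two questions: what happens when $p\mid m$, and what integrality says about the cohomological cone. Theorem \ref{cy} answers both for Calabi--Yau orbifolds and primes $p>\dim\X+1$ congruent to $1$ modulo the exponent of the isotropy groups. For a Calabi--Yau manifold this means all $p>\dim\X+1$. The conditions at all $p$-power roots of unity merge into one identity over $\Z_p[[q-1]]$. Its value at $q=1$ is a Frobenius structure on the quantum connection.

The closest arithmetic results that we know concern special cases. Integrality of expansions at roots of unity is proved for scalar admissible series in \cite{GSWZ}, from which we take the idea of re-expanding $p$-adically between roots of unity. For quiver varieties, Koroteev and Smirnov \cite{KS} prove the cancellation of poles between $q$ and $q^{p^2}$. Smirnov \cite{Sm} constructs a Frobenius intertwiner for $T^*\mathbb P^n$. Frobenius structures of mirror families were related to instanton numbers in \cite{KSV}, and their constant terms were computed in examples in \cite{BV}. The $p$-adic Gamma class of a quantum connection comes from Bai, Pomerleano and Seidel \cite{BPS}, who conjecture an overconvergent Frobenius structure in the monotone case. The module built in Section \ref{sec:cy} is modelled on Wach modules \cite{Be}. Our argument uses no mirror.

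The results have the following limits. Our lattices lie in cohomology, so they do not see torsion, and for stacky targets they are spanned by algebraic classes. We do not treat the remaining primes in Theorem \ref{cy}, nor the conjecture of \cite{BPS}.

Section \ref{sec:local} proves the characterization over $\C$, following the method of \cite{GT,G9,TT}. Sections \ref{sec:int} and \ref{sec:cy} prove the integral statements. Both rest on Weierstrass division: an element of $\Z_p[[q-1]]$ divided by a power of $1-q^{p^j}$ is integral as soon as it has no poles.

\section{Preparatory materials}

\subsection{Inertia stacks}
Let $\X$ be a connected smooth proper Deligne--Mumford stack over $\C$ with projective coarse space. Let $N$ be the least common multiple of the orders of the automorphisms of its points. We write $(x,g)$ for points of $I\X$, and $(x,g,h)$ with $gh=hg$ for points of $II\X$. Put $H=H^{\rm ev}(II\X,\C)$ and $\e(\tau)=e^{2\pi i\tau}$.

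For a root of unity $\lambda$ define, with principal branches,
\[
s_\lambda(\xi)=-\log(1-\lambda^{-1}e^{-\xi})\quad(\lambda\ne1),\qquad s_1(\xi)=\log\frac{\xi}{1-e^{-\xi}} .
\]
If an automorphism $\sigma$ of finite order acts on a bundle $V$ with eigenbundles $V_\lambda$, put
\[
\ch_\sigma V=\sum_\lambda\lambda\ch V_\lambda,\qquad \td_\sigma V=\exp\sum_\lambda\sum_\xi s_\lambda(\xi),
\]
where $\xi$ runs over the Chern roots of $V_\lambda$. The topological group $K^0(I\X)$ is finitely generated, and $\ch_h$ identifies its complexification with $H$ \cite{AR}.

A \emph{root} on a component of $II\X$ is a triple $(\xi,\alpha,\beta)$ with $0\le\alpha,\beta<1$. Here $\xi$ is a Chern root of the summand of $T_\X$ on which $g$ and $h$ act by $\e(\alpha)$ and $\e(\beta)$.

\subsection{The loop space}
Let $\Lambda=\C[[Q_1,\dots,Q_\ell]]$, with maximal ideal $\Lambda_+$. Some of the $Q_i$ are Novikov variables: the exponents of $Q^d$ are the degrees of $d$ on finitely many ample line bundles of the coarse space. The others are parameters. The Adams operation $\Psi^j$ is $\C$-linear, sends $Q_i$ to $Q_i^j$, and multiplies $H^{2i}$ by $j^i$. All $\Lambda$-modules are $\Lambda_+$-adically completed.

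Put $q=\e(\tau)$. The loop space $\K$ consists of power series $\bff$ in $Q$ whose coefficients are $H$-valued rational functions of $q^{1/N}$. We allow poles only at $0$, $\infty$ and roots of unity, and require
\[
\bff(\tau+1;g,h)=\bff(\tau;g,gh).
\]
Then $\K=\K_+\oplus\K_-$, where $\K_+$ consists of Laurent polynomials and $\K_-$ of functions regular at $0$ and vanishing at $\infty$. The space $\K_+$ is spanned by the elements $\ch_h(E)q^\alpha$, where $E$ is a bundle on $I\X$ on which $g$ acts by $\e(\alpha)$.

Let $\K_+^\Z$ be the $\Z$-span of these elements with $E$ algebraic. It is a free $\Z[q^{\pm1}]$-module of finite rank. Fix a basis $\{\Phi_a\}$ of $\K_+$ over $\Lambda[q^{\pm1}]$, each element being a class times a power of $q$, which contains a basis of $\K_+^\Z$.

For $\rho=\nu/m\in\Q$ in lowest terms, $m>0$, we write $\bff_\rho$ for the Laurent expansion of $\bff$ in
\[
z=2\pi i(m\tau-\nu),
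\]
and $[\bff_\rho]_+$ for its regular part.

\subsection{The $J$-function}
Let $\overline\K_{0,1+n}(\X,d)$ be the stack of twisted stable maps with markings $p_0,\dots,p_n$ \cite{AGV}. The marking $p_i$ is a gerbe of some order $r$, with cotangent line $L_i$. Its canonical generator acts on $L_i$ by $\e(-1/r)$. The descendant class of the coarse curve is denoted by $\psi_i$. An input $\ch_h(E)q^\alpha$ at $p_i$ stands for the bundle $f^*E\otimes L_i^{r\alpha}$, which descends from the gerbe to the moduli stack.

For $\bx,\bt\in\Lambda_+\K_+$ put
\begin{equation}\label{J}
J(\bx,\bt)=1-q+\bx+\bt+\sum_{n',n,d}\frac{Q^d}{n'!}\,
\ev_*\!\left(\frac{\mathcal O^\vir\otimes\bx(L)^{\otimes n'}\otimes\bt(L)^{\otimes n}}{1-q^{1/r}L_0}\right)^{S_n}.
\end{equation}
Here $1-q$ is supported on the sector $g=1$. The map $\ev$ goes from the gerbe $p_0$ over $\overline\K_{0,1+n'+n}(\X,d)$ to $I\X$, and is composed with $g\mapsto g^{-1}$. The group $S_n$ permutes the markings carrying $\bt$, as in \cite{G9}. Let $\cL_\bt\subset\K$ be the range of $\bx\mapsto J(\bx,\bt)$.

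The use of $K^0(I\X)$ as state space goes back to \cite{JKK}; see also \cite{GW}. To obtain the function of \cite{TT}, take $\bt=0$, and keep only integer powers of $q$ in $\bx$ and in the expansion of $J$ at $q=0$.

\subsection{Kawasaki Riemann--Roch}
Consider a proper Deligne--Mumford stack $M$ with a perfect obstruction theory. Assume that the theory has a global resolution and that $M$ embeds in a smooth proper Deligne--Mumford stack. The virtual Kawasaki formula says that the Riemann--Roch class of $V\otimes\mathcal O^\vir$ on $IM=\{(y,\sigma)\}$ is
\[
\ch_\sigma(V)\td_\sigma(T^\vir)\cap[IM]^\vir
\]
\cite{To1,RS}. This class commutes with proper push-forward \cite{Toen}. The hypotheses hold for our moduli stacks and their quotients by $S_n$, since these are quotient stacks with projective coarse spaces \cite{AGOT,Kr}.

Let $\M$ be the union of the inertia stacks of all $[\overline\K_{0,1+n}(\X,d)/S_n]$. Its points are stable maps $(\cC,f)$ with a symmetry $\sigma$ fixing $p_0$. At a fixed marking, $\sigma$ has $r$ lifts $h$, which differ by powers of $g$. If $h$ acts on $L_i$ by $\e(\rho/r)$, the marking $p_i\neq p_0$ contributes the class $(\bx+\bt)(\rho+\psi_i/2\pi i;g,h)$. A cycle of $j>1$ markings contributes $\Psi^j$ of the class defined in this way by $\bt$ and $\sigma^j$. Let $\Theta$ be the product of these classes with $Q^d\td_\sigma(T^\vir)\cap[\M]^\vir$. Then
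\begin{equation}\label{JK}
J(\bx,\bt)=1-q+\bx+\bt+\frac1{\td_h(T_\X^g)}\,\ev_*\frac{\Theta}{1-q^{1/r}\ch_hL_0}.
\end{equation}
The push-forward goes from the $r$-fold cover of $\M$ given by the lifts $h$ at $p_0$ to the rigidification of $II\X$ along $g$. We use \eqref{JK} as the definition of $J$ for inputs which are not integral combinations of algebraic bundles.

\section{Fake Gromov--Witten invariants}\label{sec:fake}

Let $\W$ be a smooth proper Deligne--Mumford stack with projective coarse space. Let $E=\bigoplus E_\lambda$ be a bundle on $\W$, with $\sigma$ acting on $E_\lambda$ by $\lambda$. The \emph{twisted cone} of $(\W,E)$ consists of the series
\begin{equation}\label{tw}
-z+\bu(z)+\frac1{\td_\sigma(E^{\rm inv})}\sum_{n,d}\frac{Q^d}{n!}\ev_*\Big(\frac{r\,\td_\sigma(R\pi_*f^*E)}{-z-\psi_0}\prod_{i=1}^n\bu(\psi_i)\cap[\overline\K_{0,1+n}(\W,d)]^\vir\Big).
\end{equation}
Here $\ev$ is the inverted evaluation map to the rigidified inertia stack, and $E^{\rm inv}$ is the invariant part of $E$ on $I\W$. The input $\bu\in H^{\rm ev}(I\W)[[z]]\otimes\Lambda$ is congruent modulo $\Lambda_+$ to a scalar series divisible by $z^2$. The sum makes sense for dimension reasons. For the same reason, each tangent space is congruent to $H^{\rm ev}(I\W)[[z]]$ modulo $\Lambda_+$.

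Let $\sS_\theta(Q,z)$ be the fundamental solution of the untwisted theory,
\[
\sS_\theta\phi=\phi+\sum_{a,n,d}\frac{Q^d}{n!}\Big\langle\phi,\theta,\dots,\theta,\frac{\phi_a}{-z-\psi}\Big\rangle_{0,n+2,d}\phi^a .
\]
With Bernoulli polynomials $B_j$ and $s^{(-1)}(\xi)=\int_0^\xi s$, put
\begin{equation}\label{Delta}
\Delta_\lambda(\xi,\alpha)=\exp\sum_{j\ge0}\frac{B_j(\alpha)}{j!}\,s_\lambda^{(j-1)}(\xi)\,z^{j-1}.
\end{equation}
Let $\Delta$ be the product of the $\Delta_\lambda(\xi,\alpha)$ over all Chern roots $\xi$ of the $E_\lambda$ on $I\W$, where $\alpha\in[0,1)$ is the age of $\xi$.

\begin{theorem}[{Tseng \cite{Ts}; we use the normalization of \cite[Theorem 4.1]{CCIT}}]\label{tseng}
Multiplication by $\Delta$ carries the untwisted cone to the twisted one. In particular, each tangent space to the twisted cone has the form $\Delta\sS_\theta H^{\rm ev}(I\W)[[z]]$.
\end{theorem}

The theorem is proved with the Taylor coefficients of the $s_\lambda$ as formal variables. They can be given their numerical values. Indeed, the constant terms enter only through the ranks of the $R\pi_*f^*E_\lambda$. By homogeneity, the coefficient of a fixed monomial in $Q$ and $z$ is a polynomial in the other Taylor coefficients. Modulo $\Lambda_+$, the class $\theta$ equals the coefficient $\theta_0$ of $1/z$ in $\log\Delta$.

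\begin{lemma}\label{flow}
Let $B\Z/M$ act on $\W$, and let $a$ be the automorphism of the identity of $\W$ given by the generator. Then every tangent space to the untwisted cone is invariant under the translation $(w,c)\mapsto(w,ac)$ of $I\W$.
\end{lemma}

\begin{proof}
Genus $0$ invariants of $\W\times B\Z/M$ are $1/M$ times those of $\W$, provided the $\Z/M$-monodromies add up to $0$ \cite{AJT}. The automorphism $(w,P)\mapsto(P\cdot w,P)$ of this product sends the sector $(c,b)$ to $(a^bc,b)$. So an invariant of $\W$ is unchanged if one insertion is translated by $a$ and another by $a^{-1}$. The Poincar\'e pairing has the same property. Hence translation commutes with $\sS_\theta$.
\end{proof}

Put $\Y=I\X=\{(x,h)\}$, so that $I\Y=II\X$. The \emph{fake cone} $\cL^f$ is the twisted cone of $\Y$ and the bundle $T_\X$ with $\sigma=h$. We take its points congruent to $1-e^z$ modulo $\Lambda_+$. Its tangent spaces are direct sums over the components of $\Y$.

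\section{The main theorem}

\subsection{Statements}
Let $\rho=\nu/m$, and choose integers $k,l$ with $km-l\nu=1$. Define
\[
(\bff|\rho)(\tau;g,h)=\Psi^m\bff\big(m^2(\tau-\rho);\,g^kh^l,\,g^\nu h^m\big).
\]
This operation turns expansions at $0$ into expansions at $\rho$, replacing $z$ by $mz$. When it is applied to a module, we take the span of the image.

For a root $(\xi,\alpha,\beta)$, let $\alpha'$ be the fractional part of $k\alpha+l\beta$. Let $u$ run over the $m$ elements of $(\Z-\alpha)\cap(0,m]$, and put $\lambda_u=\e(\beta-u\rho)$. The $\lambda_u$ are the $m$-th roots of $\e(\nu\alpha+m\beta)$, and
\begin{equation}\label{age}
\e(\alpha')\lambda_u^{-l}=\e(-u/m).
\end{equation}
Define
\begin{equation}\label{nabla}
\nabla_\rho=\prod_{\rm roots}\prod_u\frac{\Delta_{\lambda_u}(\xi,1-u/m)}{\Delta_{\lambda_u}(\xi,\alpha')}.
\end{equation}
The terms $j=0$ of \eqref{Delta} cancel, so $\nabla_\rho$ is an invertible power series in $z$.

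Let $F$ be the $\C(q)$-linear operator sending $\Phi_a$ to the derivative of $\bx\mapsto J(\bx,\bt)$ at $\bx=0$ in the direction $\Phi_a$. Call $\bt$ \emph{integral} if it lies in $\K_+^\Z[[Q]]$. In that case \eqref{J} shows that $F$ has integer Taylor coefficients at $q=0$ on $\K_+^\Z$. Its matrix on $\K_+^\Z$ therefore has entries in $\Z[q^{\pm1},(1-q^j)^{-1}:j\ge1][[Q]]$. Also $F\equiv1$ modulo $\Lambda_+$.

Given a prime $p$, fix an isomorphism $\C\cong\overline\Q_p$. Let $O$ be the ring of integers in a sufficiently large finite extension of $\Q_p$. The \emph{integral tangent lattice} $\T^O_\rho$ is the $O[[q-\e(\rho)]][[Q]]$-span of the expansions $(F\Phi_a)_\rho$ with $\Phi_a\in\K_+^\Z$.

\begin{theorem}\label{main}
Let $\bt\in\Lambda_+\K_+$. Then $J(0,\bt)_0$ lies on $\cL^f$. Let $\T$ be the tangent space at this point, and put $\T_\rho=\nabla_\rho\cdot(\T|\rho)$.
\begin{enumerate}
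\item[(I)] An element $\bff\in\K$ with $\bff\equiv1-q$ modulo $\Lambda_+$ lies on $\cL_\bt$ if and only if
\[
\bff_0\in\cL^f\qquad\text{and}\qquad\bff_\rho\in\T_\rho\quad\text{for all }\rho\in\Q\setminus\Z .
\]
\item[(II)] Let $\bt$ be integral and $m>1$. Suppose that $\nu$ and $l$ are multiples of the largest divisor of $N$ prime to $m$. Then for every prime $p\nmid m$,
\[
\T^O_\rho=\varepsilon\,\nabla_\rho\cdot(\T^O_0|\rho).
\]
Here $\varepsilon=1$ if $p\nmid N$. If $p\mid N$, then $\varepsilon$ is a locally constant root of unity on $II\X$, depending only on the component of $\Y$ which contains $(x,g^\nu h^m)$.
\end{enumerate}
\end{theorem}

The condition on $\nu$ and $l$ can be met for every root of unity $\e(\rho)$, since both may be changed by multiples of $m$. The factor $\varepsilon$ is a choice of branches in $\nabla_\rho$, and it preserves $\T_\rho$. Part (I) needs no assumption on the pairing in K-theory.

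\begin{remark}\label{compare}
For manifolds, part (I) is the characterization of \cite{GT,G10}. The fake theory of \cite{TT} is built on $\X$, and omits the symmetries of a stable map which act trivially on the domain. These do contribute. For $\X=B\Z/2$ and $\bx=Q(1-\mathrm{sign})$ in the untwisted sector, $J(\bx,0)=(1-q)e^{\bx/(1-q)}$ has a pole at $1$. The ordinary Chern character of $\bx$ vanishes, and so do all the fake correlators of \cite{TT} with this input.
\end{remark}

\begin{remark}
No prime dividing $m$ can be allowed in (II). For the point and $\bt=Q$ one has $F=1/(Q;q)_\infty$ \cite[Theorem 2]{G10}. The two sides of (II) differ by the factor $(Q;q)_\infty/(Q^m;q^{m^2})_\infty$. At $q=\e(\rho)$ its coefficient of $Q^{m-1}$ is a root of unity divided by $(q;q)_{m-1}=m$.
\end{remark}

Now suppose that $\X$ is \emph{Calabi--Yau}, meaning that $c_1(\X)=0$ rationally and all ages are integers. Let $p>\dim\X+1$ be an odd prime with $p\equiv1\pmod N$. Let $H_\X=H^{\rm ev}(I\X,\C)$ be the summand $h=1$ of $H$, graded by the complex Chen--Ruan degree $\deg$. Let $K\subset H_\X$ be the $\Z_p$-span of the Chern characters of algebraic bundles on $I\X$. It is graded, because a suitable $\Psi^j$ has eigenvalues which are distinct modulo $p$. Put $\fS=\Z_p[[q-1]]$, and write $M^\natural=(q-1)^{\deg}M(q-1)^{-\deg}$ for an operator $M$. With Morita's function $\Gamma_p$, define
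\[
\widehat\Gamma_p=(-1)^{\age}\prod_{\rm roots}\big(-\Gamma_p(1-\alpha-\xi)\big).
\]

\begin{theorem}\label{cy}
There are an input $\bt$ with coefficients in $\K_+^\Z\otimes\Z_p$ and explicit units $U\in K\otimes\fS$, $\Gamma_{p,q}\in K\otimes\fS[\frac1{q-1}]$ with the following property. Let $S$ be the normalized frame (Section \ref{sec:frames}) of the part $h=1$ of $U\T^{\Z_p}_0$, and put
\[
\overline S(q,Q)=\frac1{p-1}\sum_{\gamma\in\Z_p,\ \gamma^{p-1}=1}\gamma^{\deg}S(q^\gamma,Q)\gamma^{-\deg}.
\]
Then $\overline S{}^\natural|_{q=1}=\sS_0(Q,1)$, and
\[
\big(\overline S(q,Q)^{-1}\,\Gamma_{p,q}\,\overline S(q^p,Q^p)\big)^\natural
\]
is an automorphism of $K\otimes\fS[[Q]]$. Its value at $q=1$ is
\[
\Fr=\sS_0(Q,1)^{-1}\,\widehat\Gamma_p\,\sS_0(Q^p,p).
\]
In particular, $\Fr$ is an automorphism of $K[[Q]]$.
\end{theorem}

Here $\sS_0$ is the fundamental solution of the small quantum cohomology of $\X$. By homogeneity, $\sS_0(Q^p,p)=p^{-\deg}\sS_0(Q^p,1)p^{\deg}$. Thus $\Fr\circ p^{-\deg}$ intertwines the quantum connection with its pull-back under $Q\mapsto Q^p$.

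If $\X$ is a manifold, the coefficients of $F$ are algebraic correspondences, which act on integral topological K-theory. Both theorems then hold for the lattice spanned by all topological bundles, with the same proofs.

\subsection{Some applications}

\begin{corollary}
For integral $\bt$ and any prime $p$, the reduction modulo $p$ of the tangent lattice is determined at every point of $\overline{\mathbb F}{}_p^\times$ by its completion at $q=1$.
\end{corollary}

\begin{proof}
Each such point lifts to a root of unity of order prime to $p$. Apply Theorem \ref{main}(II).
\end{proof}

\begin{corollary}
In Theorem \ref{cy}, let $\dim\X=3$ and $\mathcal F=\sum_{d\ne0}Q^d\deg[\overline\K_{0,0}(\X,d)]^\vir$. Then $\mathcal F(Q)-p^{-3}\mathcal F(Q^p)\in\Z_p[[Q]]$.
\end{corollary}

\begin{proof}
Write $\sS_0=\sum S_jz^{-j}$. The string and dilaton equations give $S_11=0$, $\int_\X S_1\phi=0$ for all $\phi$, and $\int_\X S_31=2\mathcal F$. So $\int_\X\Fr(1)$ is a constant minus $2(\mathcal F(Q)-p^{-3}\mathcal F(Q^p))$. The integral over $\X$ is $p$-integral on $K$, by Lemma \ref{lattice} and Kawasaki's formula.
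\end{proof}

For manifolds this corollary is the $p$-integrality of the genus $0$ Gopakumar--Vafa numbers, which is known \cite{IP}. Chou and Lee \cite{CL} derived it from quantum K-theory.

\section{Proof of Theorem \ref{main}(I)}\label{sec:local}

In this section $\Psi^j$ also sends $z$ to $jz$.

\subsection{Cutting the nodes}
Let $\sigma$ permute $j$ copies of a virtual bundle $V$ cyclically, and call their sum $\Ind V$. Since $\prod_{\omega^j=\lambda}(1-\omega^{-1}e^{-\xi})=1-\lambda^{-1}e^{-j\xi}$, we have
\begin{equation}\label{ind}
\td_\sigma(\Ind V)=j^{-\rk V^{\sigma^j}}\,\Psi^j\td_{\sigma^j}(V).
\end{equation}

The stack of twisted curves is smooth, and its boundary has normal crossings \cite{Ol}. The normal line of the branch of the boundary given by a node is the \emph{smoothing line} $L_+^{-1}\otimes L_-^{-1}$. Hence
\[
T^\vir=T^{\log}+\mathcal N,\qquad T^{\log}=R\pi_*(f^*T_\X-\omega_{\log}^{-1}),
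\]
where $\mathcal N$ is locally the sum of $\mathcal O(D)-\mathcal O$ over the branches $D$.

Take $(\cC,f,\sigma)\in\M$. As $\sigma$ fixes $p_0$, none of its powers exchanges the two sides of a node. Consider an orbit of $j$ nodes. Let $w$ be the first Chern class of the smoothing line of one of them, and let $\lambda$ be the eigenvalue of $\sigma^j$ on that line. If $\lambda\ne1$, the orbit persists on the whole component of $\M$. By \eqref{ind} it contributes $j/(1-\lambda^{-1}e^{-jw})$ to $\td_\sigma\mathcal N$. If $\lambda=1$, we call the orbit \emph{smoothable}. It then defines a virtual divisor of $\M$ with normal class $w$, and contributes
\[
1+w\cdot j\Big(\frac1{1-e^{-jw}}-\frac1{jw}\Big).
\]
Expanding the product writes $\Theta$ as a sum over sets of orbits containing all the non-smoothable ones. Each term is pushed forward from the stratum where these orbits are chosen. We cut the curve at the chosen nodes.

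A boundary stratum is a fiber product over the rigidified inertia stack, compatibly with obstruction theories \cite[Section 5]{AGV}. Passing to inertia stacks and fixed parts gives the same description for the strata of $\M$. By the normalization sequence, $T^{\log}$ is the sum of its analogues for the pieces, minus $\Ind(T_\X^g-1)$ for each cut orbit. The term $\td_\sigma(\Ind1)=1/j$ cancels the factors $j$ above. So a cut orbit has the weight
\begin{equation}\label{edge}
\frac1{\td_\sigma(\Ind T_\X^g)}\Big(\frac1{1-\lambda^{-1}e^{-jw}}-\frac{\delta_{\lambda,1}}{jw}\Big).
\end{equation}

Call the piece containing $p_0$ the \emph{stem}. Its special points are its markings and its cut nodes. All its remaining nodes are smoothable. Suppose that $\sigma$ acts on the coarse tangent line at $p_0$ by $\e(\rho)$, with $\rho=\nu/m$. Moving outwards from $p_0$, we see that $\sigma^m$ is trivial on every component of the coarse stem. It is trivial on the smoothing lines too, so it is not a ghost automorphism. Thus $\sigma^m$ is trivial on the twisted stem. If $m>1$, the invariant components form a chain, and $\sigma$ fixes exactly one further smooth point $\infty$ of the stem. It acts on the coarse cotangent line there by $\e(\rho)$. All other smooth points have orbits of length $m$.

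\begin{lemma}\label{inputs}
Sum over the two kinds of special point and over everything attached to the stem. This gives the following inputs on the stem.
\begin{enumerate}
\item If $m=1$, each special point other than $p_0$ has the input $[J(\bx,\bt)_0]_+-1+e^z$ at $z=\psi$.
\item If $m>1$, each free orbit of special points has the input $\Psi^m\big([J(0,\bt)_0]_+-1+e^z\big)$ at $z=\psi$.
\item If $m>1$, we may always mark $\infty$, with the input $[J(\bx,\bt)_\rho]_+$ at $z=m\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a fixed special point. A marking gives $\bx+\bt$. At a cut node, the sum over all further cuts of the attached curve gives back $\Theta$. For $j=1$, the weight \eqref{edge} is the kernel of \eqref{JK} with $q^{1/r}$ replaced by the cotangent line of the stem, and with the term $1/w$ removed. That term produces exactly the principal part of \eqref{JK}. So the total is the regular part of $J-(1-q)$. This proves (1).

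If $\infty$ is not special, its isotropy is trivial. Marking it does not affect stability, because a contracted end of the chain carries a free orbit of special points. It adds the moving line $L_\infty^{-1}$ to $T^{\log}$, which is compensated by the input $1-q$. This proves (3).

At a free orbit of nodes, $m$ copies of one curve with the symmetry $\sigma^m$ are attached. None of their markings is fixed, so $\bx$ does not occur. Let $e$ be the relative virtual dimension of the evaluation map of one copy. By \eqref{ind} and \eqref{edge}, the integrand is $m^{-e}\Psi^m$ of the integrand for one copy. Push-forward turns $m^{-e}\Psi^m$ into $\Psi^m$. This proves (2).
\end{proof}

\subsection{Stem theory}
Write $(x,\eta)$ for points of $\Y$. Let $\Y_m$ be the rigidification of $\Y\times B\Z/mN$ along the central subgroup of order $N$ generated by $(\eta,m)$. It maps to $B\Z/m$, and the corresponding torsor is $\Y\to\Y_m$. The sectors of $\Y_m$ are thus graded by a \emph{monodromy} in $\Z/m$.

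For $\lambda^{mN}=1$, take the $\lambda^m$-eigenbundle of $\eta$ in $T_\X$, and let $1\in\Z/mN$ act on it by $\lambda^{-1}$. It descends to a bundle $E_\lambda$ on $\Y_m$. Put $E=\bigoplus E_\lambda$. For $m=1$ this is the pair defining $\cL^f$.

\begin{lemma}\label{stem}
Stems, with $\infty$ marked if $m>1$, are the same as genus $0$ twisted stable maps $f'\colon\cC'\to\Y_m$ with monodromy $-l$ at $p_0$, $l$ at $\infty$, and $0$ at the other, unordered, markings. The virtual classes agree. The degree of $f$ is $m$ times that of $f'$, and the $\lambda$-part of $R\pi_*f^*T_\X$ is $R\pi'_*f'^*E_\lambda$.
\end{lemma}

\begin{proof}
Since $\sigma^m$ is trivial on the stem $\cC$, it is an automorphism $\eta$ of $f$, that is, a lift of $f$ to $\Y$. The action of $\sigma$ gives a representable map $[\cC/(\Z/mN)]\to\Y\times B\Z/mN$, which sends $\sigma^m$ to $(\eta,m)$. Rigidifying both sides gives $f'$ on $\cC'=[\cC/(\Z/m)]$. The nodes of $\cC'$ are balanced exactly because those of $\cC$ are smoothable.

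Conversely, pull $\Y\to\Y_m$ back to $\cC'$. With the given monodromies the cover is connected of genus $0$. The two constructions work in families and are mutually inverse. They preserve stability, since $\omega_{\log}$ pulls back.

Sections of $f'^*E_\lambda$ are $\lambda$-eigensections of $f^*T_\X$. For $\lambda=1$ we have $E_1=T_{\Y_m}$. Equivariant deformations of $\cC$ are deformations of $\cC'$, so the obstruction theories agree. The monodromies are computed next.
\end{proof}

At $\infty$, let $g$ be the canonical generator, and let $h$ be the lift of $\sigma$ acting on the cotangent line by $\e(\rho/r)$. Then $g^ah^b$ acts on the tangent line by $\e((am-b\nu)/rm)$. Hence $\eta=g^\nu h^m$. The isotropy of $\cC'$ has order $rm$, and its canonical generator maps to $(g^kh^l,l)$. We identify $II\X$ with the union of the sectors of monodromy $l$ by
\begin{equation}\label{sector}
(x,g,h)\mapsto\big(x,\ g^\nu h^m,\ (g^kh^l,l)\big).
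\end{equation}
After rigidification both sides have the isotropy group $Z(g,h)/\langle g\rangle$, where $Z$ denotes the centralizer. So \eqref{sector} is compatible with push-forwards. The same description holds at $p_0$ after inversion. At both ends $\psi'=m\psi$, and $\td_\sigma(E^{\rm inv})=\td_h(T_\X^g)$.

It remains to treat the term $-R\pi_*\omega_{\log}^{-1}$ of $T^{\log}$. We may add the trivial bundle $R\pi_*\mathcal O$ to it. Put $c=c_1(\omega_{\log})$ on $\cC'$; this class vanishes on markings and nodes. By Grothendieck--Riemann--Roch, each of the $m$ eigenparts then has Chern character $\pi'_*(ce^{-c})$. So the term contributes
\begin{equation}\label{kappa}
m^{-\pi'_*c}\exp\pi'_*\Big(c\log\frac{mc}{e^{mc}-1}\Big).
\end{equation}
For $m>1$, the number $\pi'_*c$ counts the free orbits of special points. The first factor therefore divides each of their inputs by $m$.

A factor $\exp\pi'_*(c\log\varphi(c))$ with $\varphi(0)=1$ is equivalent to adding $z(1-1/\varphi(z))$ to the input. This is the usual expression of $\kappa$-classes by extra markings; see \cite{To2} for orbifolds. Stems which become stable only with the extra markings contribute nothing, for dimension reasons. For \eqref{kappa} the added input is $z+(1-e^{mz})/m$.

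\subsection{Expansion at $1$}
The principal part of \eqref{JK} at $\rho$ comes from the locus where $h$ acts on the tangent line at $p_0$ by $\e(\rho/r)$. There the kernel has the principal part $rm/(-z-\psi'_0)$.

Take $\rho=0$. By Lemmas \ref{inputs} and \ref{stem} and by \eqref{kappa}, the principal part of $J(\bx,\bt)_0$ is the sum in \eqref{tw} for $\Y$, with $\bu=z+[J(\bx,\bt)_0]_+$. Hence $J(\bx,\bt)_0\in\cL^f$.

\subsection{Expansions at other roots of $1$}
Let $m>1$. The same facts show that $J(\bx,\bt)_\rho$ is the derivative of \eqref{tw} for $(\Y_m,E)$, in the direction of its own regular part. The Novikov variables are $Q^m$. The derivative is taken at
\[
\bu=z+m^{-1}\Psi^m[J(0,\bt)_0]_+,
\]
which has monodromy $0$. The tangent space at this point splits according to monodromy. Let $\T^{(0)}$ and $\T^{(l)}$ be the summands of monodromy $0$ and $l$, so that $J(\bx,\bt)_\rho\in\T^{(l)}$.

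We first compute $\T^{(0)}$. A genus $0$ map to $\Y_m$ with all monodromies zero lifts to $\Y$, uniquely once the lift at $p_0$ is chosen. So the push-forwards in \eqref{tw} may be computed on $\Y$, where $E=\Ind T_\X$. Apply \eqref{ind} to a term with $n$ inputs. The relative virtual dimension of $\ev$ is $n-2$ plus the rank of the fixed part of $R\pi_*f^*T_\X-T^g_\X$. The kernel $1/(-z-\psi_0)$ has degree $-1$. Counting powers of $m$, we find that $m^{-1}\Psi^m$ maps $\cL^f$ into the twisted cone of $\Y_m$. Thus $\T^{(0)}$ is spanned by $\Psi^m\T$.

Now $B\Z/mN$ acts on $\Y_m$. Translation by $(1,-l)$ sends the sector \eqref{sector} to the sector $(g^kh^l,0)$. A root gives one Chern root of each $E_{\lambda_u}$. Its age is $\alpha'$ on the second sector, and $1-u/m$ on the first, by \eqref{age}. Theorem \ref{tseng} and Lemma \ref{flow} give
\[
\T^{(l)}=\nabla_\rho\cdot(\T|\rho)=\T_\rho .
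\]
This proves that the conditions are necessary. It also shows that $\T_\rho$ does not depend on $k,l$.

For the converse, let $\bff$ satisfy the conditions. Choose $\bx$ such that $\bff-J(\bx,\bt)\in\K_-$, and suppose that this difference vanishes modulo $\Lambda_+^d$. The spaces $\T_\rho$ and the tangent spaces to $\cL^f$ are $H[[z]]$ modulo $\Lambda_+$. So the degree $d$ part of the difference has no poles, and hence vanishes. By induction, $\bff=J(\bx,\bt)$. \qed

\medskip
The same induction computes $J(0,\bt)$, since for $m>1$ the space $\T_\rho$ modulo $\Lambda_+^{d+1}$ depends only on $J(0,\bt)$ modulo $\Lambda_+^d$. For $\rho\in\Z$ we take $l=0$ from now on. Differentiating the conditions and reducing modulo $\Lambda_+$ gives:
\begin{equation}\label{basis}
\text{for every $\rho\in\Q$, the $(F\Phi_a)_\rho$ form a basis of $\T_\rho$ over $\Lambda[[z]]$.}
\end{equation}

\section{Proof of Theorem \ref{main}(II)}\label{sec:int}

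Fix $p\nmid m$. A subscript $p$ or $p'$ denotes the $p$-part or the prime-to-$p$ part of an integer or of an element of finite order. Thus $N_p$ divides $\nu$ and $l$. Put $v=\e(\tau-\rho)$ and $\mathbb L_\rho=\K_+^\Z\otimes_{\Z[q^{\pm1}]}O[[v-1]]$. This is a finite free algebra over $O[[v-1]]$.

\subsection{The classical lattice}
Let $Z\subset II\X$ be the locus where $h_p=1$, and put $\pr(x,g,h)=(x,g,h_{p'})\in Z$.

\begin{lemma}\label{lattice}
Let $M$ be the $O$-span of the $\ch_hE$, with $E$ algebraic on $I\X$. Let $M'$ be the $O$-span of the $\ch_{h_p}\pr^*V$, with $V$ algebraic on $Z$. If $O$ contains the $N$-th roots of unity, then $M=M'$.
\end{lemma}

\begin{proof}
Decompose bundles under $h_{p'}$. This gives $M\subset M'$, and shows that $M'$ is also spanned by the $\ch_h\pr^*V$.

For the other inclusion, write $(x,g,h_1)$ for points of $Z$. Choose a bundle $W$ on $\X$ on which the isotropy groups act faithfully \cite{Kr}. Let $W_\lambda$ be its $h_1$-eigenbundles on $Z$. Consider
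\[
b=\prod_\lambda\prod_{\omega\ne\lambda}\ \sum_i(-\omega)^{-i}\textstyle\bigwedge^iW_\lambda,
\]
where $\omega$ runs over the $N_{p'}$-th roots of unity. At a point $(x,g,h_1,h)$ of $IZ$, the rank of $\ch_hb$ is a unit of $O$ exactly when $h_{p'}=h_1$. So $\ch_h(b^{n!})$ converges $p$-adically to the indicator function of this locus.

The forgetful map $\iota\colon Z\to I\X$ is finite and unramified, and it identifies that locus with $II\X$. By Riemann--Roch, $\ch_h\iota_*(b^{n!}V)$ converges to $\ch_h\pr^*(V\otimes\lambda_{-1}N_\iota^\vee)$. The lattice $M$ is closed, so it contains this class. The element $h_1$ has no invariants in $N_\iota$. Hence $\ch_h\pr^*\lambda_{-1}N_\iota^\vee$ has unit rank, and is a unit of the finite $O$-algebra $M'$. Therefore $M'\subset M$.
\end{proof}

The function $v^\alpha$ is a unit of $O[[v-1]]$ when $\alpha\in\Z_p$. So $\mathbb L_\rho$ is spanned by the elements $\ch_{h_p}(\pr^*V)v^\alpha$, where $\alpha\in\Z[1/p]$ and $g_p$ acts on $V$ by $\e(\alpha)$.

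\begin{lemma}\label{classical}
The operation $\bff\mapsto\bff|\rho$ takes a basis of $\mathbb L_0$ to a basis of $\mathbb L_\rho$.
\end{lemma}

\begin{proof}
The substitution $A(g,h)=(g^kh^l,g^\nu h^m)$ acts on $p$-parts by $(g_p^k,h_p^m)$, and $km\equiv1\pmod{N_p}$. So it preserves $Z$ and commutes with $\pr$. The generator given by $(V,\alpha)$ goes to the one given by $(\Psi^mA^*V,m^2\alpha)$. At $v=1$ the operation is $\Psi^mA^*$ on $M$. Its eigenvalues are powers of $m$ times roots of unity, so its determinant is a unit.
\end{proof}

\subsection{The multiplier}
For $\operatorname{Im}\tau>0$ put
\[
\Gamma=\prod_{\rm roots}\ \prod_{u\in\Z-\alpha,\ u>0}\big(1-\e(u\tau-\beta)e^{-\xi}\big)^{-1},\qquad G_\rho=\frac{\Gamma}{\Gamma|\rho}.
\]
Let $y=v^m=e^z$ and $(a;y)_\delta=(a;y)_\infty/(ay^\delta;y)_\infty$. Group the factors of $\Gamma$ by $u$ modulo $m$, and split each factor of $\Gamma|\rho$ into $m$ linear factors. This gives
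\begin{equation}\label{G}
G_\rho=\prod_{\rm roots}\prod_{0<u\le m}(a_u;y)_{\delta_u}^{-1},\qquad a_u=\lambda_u^{-1}e^{-\xi}v^u,\qquad\delta_u=1-\frac um-\alpha' .
\end{equation}
By \eqref{age}, $\e(\delta_u)=\lambda_u^{-l}$, and $|\delta_u|<1$. The $p$-part of $\lambda_u$ is that of $\e(\beta)$, and its $l$-th power is $1$. Hence $\delta_u\in\Z_p$, and $\delta_u=0$ whenever $(\lambda_u)_{p'}=1$. We omit these trivial factors.

For $\lambda\ne1$ and $z\to0^-$, the Euler--Maclaurin formula gives
\begin{equation}\label{EM}
(\lambda^{-1}e^{-\xi+bz};e^z)_\infty^{-1}\sim e^{-\Li_2(\lambda^{-1})/z}\Delta_\lambda(\xi,1-b).
\end{equation}
So $\nabla_\rho$ is the asymptotic expansion of $G_\rho$ at $\rho$. This last statement holds for any choice of $\nu,k,l$, since $\lambda_u=1$ always forces $\delta_u=0$.

Elements of $\mathbb L_\rho$ are $H$-valued power series in $v^{1/N}-1$ with bounded coefficients. They can be re-expanded $p$-adically wherever $v^{1/N}$ is a $p$-power root of unity, that is, at each $\rho'\in\rho+N\Z[1/p]$. Write $\rho'=\nu'/m'$.

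\begin{lemma}\label{padic}
The function $G_\rho$ has an asymptotic power series at each such $\rho'$. There is a unit $G^{(p)}\in\mathbb L_\rho$ whose expansion at $\rho'$ is this series times a root of unity $\varepsilon_{\rho'}$. The latter depends only on the component of $\Y$ containing $(x,g^{\nu'}h^{m'})$. If $p\nmid N$, then $\varepsilon_\rho=1$.
\end{lemma}

\begin{proof}
Fix a joint eigenbundle of $g$ and $h_{p'}$ in $T_\X$, and fix $u$. The numbers $\delta=\delta_u$ and $\lambda=(\lambda_u)_{p'}\ne1$ are the same for all roots of this bundle. Put
\[
c(i)=\prod\frac{1-a_uy^i}{1-\lambda^{-1}},
\]
the product being over these roots. By Lemma \ref{lattice}, $c(i)\in\mathbb L_\rho$. It is congruent to $1$ modulo the radical, and it is continuous in $i\in\Z_p$. Such units form a pro-$p$ group, so $n\mapsto c(0)\cdots c(n-1)$ extends continuously to $n\in\Z_p$. Evaluate at $n=\delta$, and multiply by the unit $(1-\lambda^{-1})^\delta$ once for each root. This defines $(a_u;y)_\delta$ $p$-adically, and \eqref{G} then defines $G^{(p)}$.

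We compare the two versions of one factor at $\rho'$. Let $n$ be a power of $p$ with $n(\rho'-\rho)\in N\Z$. Write $\delta=\delta_0+n\delta_1$ with $\delta_0\in\Z_{\ge0}$ and $\delta_1\in\Z_p$. In both senses,
\[
(a;y)_\delta=(a;y)_{\delta_0}\prod_{i=0}^{n-1}(ay^{\delta_0+i};y^n)_{\delta_1}.
\]
Since $mN\delta_1\in\Z$, both $y^n$ and $y^{n\delta_1}$ take the value $1$ at $\rho'$. So \eqref{EM} applies and gives an asymptotic power series. Divide the expansion of the product over $i$ by its scalar constant term. The resulting coefficients are polynomials in $\delta_1$. For positive integers $\delta_1$ they are those of the finite product. By continuity, they also give the $p$-adic expansion.

It remains to compare the constant terms. Let $a_0$ and $y_0$ be the values of $a$ and $y$ at $\rho'$, with $\xi=0$. The two constants differ only in the meaning of $\prod_i(1-a_0y_0^i)^{\delta_1}$. So their ratio is a root of unity depending only on the coset $a_0\langle y_0\rangle$ and on $\delta$ modulo $\Z$. The coset determines $\lambda^{-1}=(a_0)_{p'}$, hence also $\delta$ modulo $\Z$. As $u$ varies, these cosets partition the $m'$-th roots of $\e(-\nu'\alpha-m'\beta)$. Thus the total ratio depends only on the eigenvalues of $g^{\nu'}h^{m'}$ on $T_\X$.

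If $p\nmid N$ and $\rho'=\rho$, then $a_0=\lambda^{-1}$ and the constants agree by definition.
\end{proof}

\subsection{Cancellation of poles}

\begin{lemma}\label{cocycle}
Let $\rho'\in\rho+N\Z[1/p]$ and $\rho_1=m^2(\rho'-\rho)$. Then $\T_{\rho'}=G^{(p)}_{\rho'}\cdot(\T_{\rho_1}|\rho)$.
\end{lemma}

\begin{proof}
Write $\rho'-\rho=i/n$ in lowest terms, so that $n$ is a power of $p$ and $N_{p'}\mid i$. Then $(\nu',m')=(\nu n+im,mn)$, and $\rho_1=m^2i/n$ in lowest terms.

View $(g,h)$ as the homomorphism $(a,b)\mapsto g^ah^b$. The substitution in $|\rho$ is composition with $B=\left(\begin{smallmatrix}k&\nu\\ l&m\end{smallmatrix}\right)$. Let $B_1$ be such a matrix for $\rho_1$. The second column of $BB_1$ is
\[
(km^2i+\nu n,\ lm^2i+mn)\equiv(\nu',m')\pmod N,
\]
because $N\mid li$. We can therefore choose the matrix for $\rho'$ congruent to $BB_1$ modulo $N$. Then $(\bff|\rho_1)|\rho=\bff|\rho'$, and so $G_{\rho'}=G_\rho\cdot(G_{\rho_1}|\rho)$.

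Take asymptotic expansions at $\rho'$, and multiply by $\T|\rho'$. This proves the claim with $G_\rho$ in place of $G^{(p)}$. The factor $\varepsilon_{\rho'}$ preserves $\T_{\rho'}$, since $\T$ is a direct sum over the components of $\Y$.
\end{proof}

To finish, define a matrix $R$, indexed by the basis of $\K_+^\Z$, by
\[
G^{(p)}\cdot\big((F\Phi_b)|\rho\big)=\sum_aR_{ab}\,F\Phi_a .
\]
In $O[[v-1]]$, each $1-q^j$ is a unit or a unit multiple of some $1-v^{p^i}$. By Lemmas \ref{classical} and \ref{padic}, each coefficient of $R$ is thus an element of $O[[v-1]]$ divided by a power of some $1-v^{p^i}$. By Lemma \ref{cocycle} and \eqref{basis}, it has no pole at any $p$-power root of unity. Weierstrass division shows that it lies in $O[[v-1]]$.

Modulo $\Lambda_+$ we have $F=1$, so $R$ is invertible by Lemmas \ref{classical} and \ref{padic}. This proves (II), with $\varepsilon=\varepsilon_\rho$. \qed

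\section{Proof of Theorem \ref{cy}}\label{sec:cy}

\subsection{The local lattices}
Let $\zeta$ run over the $p$-power roots of unity, and let $m$ denote the order of $\zeta$. Write $\zeta=\e(\rho)$ with $N\mid\nu$, and choose $l$ divisible by $N$. Since $m\equiv1\pmod N$, the substitution in $|\rho$ fixes $(g,h)$. So $\T_\rho$ has a direct summand $\T_\zeta$ on which $h=1$. Put $q=\zeta e^w$, so that $z=mw$.

By Theorem \ref{tseng}, the part $h=1$ of $\T$ is $\Delta\sS_\theta H_\X[[z]]$, where $\sS_\theta$ refers to $\X$. Here $\theta\equiv\theta_0=\sum\int_0^\xi s_1$ modulo $\Lambda_+$, and $\theta_0$ has degree at least $2$. Put $\sS^\circ_\theta=e^{\theta_0/z}\sS_\theta$, which is $1$ modulo $\Lambda_+$. Using $\sum_{\lambda^m=1}s_\lambda(\xi)=s_1(m\xi)-\log m$, we get
\begin{equation}\label{Tz}
\T_\zeta=R_\zeta\,m^{\deg}\,\sS^\circ_{\theta(Q^m)}(Q^m,m^2w)\,H_\X[[w]],
\end{equation}
where $R_\zeta$ is the numerator of \eqref{nabla} without the terms $j=0$ of \eqref{Delta}.

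A family of power series $f_\zeta(w)$ is the same as a distribution on locally polynomial functions on $\Z_p$, through $f_\zeta(w)=\int\zeta^ue^{uw}df(u)$. Elements of $\fS$ correspond to $\Z_p$-valued measures. Let $[c]$ denote push-forward under multiplication by $c\in\Z_p$, which is the substitution $q\mapsto q^c$. From now on $\gamma$ runs over the $(p-1)$-st roots of unity in $\Z_p$. Let $e_i$ be the projector to the part on which $[\gamma]=\gamma^i$.

Let $\fb_\alpha$ be the family of expansions of $q^{1-\alpha}/(1-q)$, with the pole $-1/w$ at $\zeta=1$ removed. Put $\fb=\fb_0$. For $u\in(\Z-\alpha)\cap(0,m]$, the $j$-th moment of $\fb_\alpha$ on $u+m\Z_p$ is $-m^jB_{j+1}(u/m)/(j+1)$. Therefore
\[
\log R_\zeta=\sum_{\rm roots}\int s_{\zeta^{-u}}(\xi-uw)\,d\fb_\alpha(u),\qquad \fb_\alpha|_{p\Z_p}=[p]\fb_\alpha .
\]
Write $\fb_\alpha=\fb-\mu_\alpha$, where $\mu_\alpha=(q-q^{1-\alpha})/(1-q)\in\fS$. We treat the two terms in turn.

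\smallskip
\emph{The term $\fb$.} For $j\ge2$, let $\fb^{(j)}$ be the family of $\Li_{1-j}(q)$ with the pole $(j-1)!(-w)^{-j}$ removed. Since $c_1=0$, the contribution of $\fb$ is, up to a scalar series,
\[
\exp\sum_{j\ge2}(-1)^jr_j\ch_j(T_\X),\qquad r_j=\fb*\fb^{(j)} .
\]
Here $*$ is convolution for the multiplication of $\Z_p$, so that $e_ir_j=e_i\fb*e_i\fb^{(j)}$.

If $i\not\equiv-1\pmod{p-1}$, then $e_i$ kills the pole of $q/(1-q)$, and $e_i\fb\in\fS$. In the same way $e_i\fb^{(j)}\in\fS$ if $i\not\equiv-j$. Hence
\[
r_j-e_{-j}r_j-e_{-1}r_j\in\fS .
\]
The two projectors here are distinct, because $2\le j\le\dim\X<p-1$.

\smallskip
\emph{The term $\mu_\alpha$.} By the moment formula, $\mu_\alpha(m\Z_p)=-\alpha$, and $\mu_\alpha$ takes values in $\Z-\alpha$ on all cosets of $m\Z_p$. As the ages are integers, the sum of the $\mu_\alpha$ over the roots is $\Z$-valued. This gives a meaning to multiplicative integrals $\prod_{\rm roots}\prod_u(\cdots)^{d\mu_\alpha}$. Scalar constant terms are raised to integer powers, and the rest is defined by $\exp$ and $\log$.

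Put $\varpi(q)=-\frac1{p-1}\sum_\gamma\gamma^{-1}q^\gamma$. Then $\varpi(q)/(1-q)\in1+(q-1)\fS$ and $\varpi(q^\gamma)=\gamma\varpi(q)$. Define
\[
U=\exp\Big(-\sum_{j\ge2}(-1)^j(r_j-e_{-j}r_j-e_{-1}r_j)\ch_j(T_\X)\Big)
\prod_{\rm roots}\prod_u\Big(\frac{\varpi(e^{-\xi}q^u)}{1-e^{-\xi}q^u}\Big)^{d\mu_\alpha}.
\]
It is a unit of $K\otimes\fS$, since $p>\dim\X$. Introduce a variable $s$, and put
\begin{align*}
P_\zeta&=\prod_{\rm roots}\ \prod_{u\notin m\Z_p}\varpi(e^{-\xi}q^u)^{d\mu_\alpha}\prod_{u\in m\Z_p}\Big(\frac{\varpi(e^{-\xi}q^u)}{\xi-uw}\Big)^{d\mu_\alpha},\\
\widetilde R_\zeta(s)&=P_\zeta\exp\sum_{j\ge2}(-1)^j\big(e_{-j}r_j+s^{j-1}e_{-1}r_j\big)_\zeta\ch_j(T_\X).
\end{align*}
Then $UR_\zeta=\widetilde R_\zeta(1)$ up to a scalar series.

\subsection{Normalized frames}\label{sec:frames}
Let $\fS'=\fS[(1-q^{p^i})^{-1}:i\ge0]$. By Weierstrass division, $\fS'$ is the direct sum of $\fS$ and the ring of proper fractions in $\varpi$ which it contains. Consider lattices $C_\zeta H_\X[[w]]$, where $C_\zeta\equiv1$ modulo $\Lambda_+^m$. A \emph{frame} is an operator congruent to $1$ modulo $\Lambda_+$, with coefficients in $\End(H_\X)\otimes\fS'$, whose columns span the given lattice at each $\zeta$. It is \emph{normalized} if it is $1$ plus proper fractions in $\varpi$. It is \emph{integral} if it preserves $K\otimes\fS'[[Q]]$.

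\begin{lemma}\label{frames}
There is a unique normalized frame $S$. If all $C_\zeta-1$ have coefficients in a subalgebra of $\End(H_\X)[s]$, then so has $S-1$. If some frame is integral, then so is $S$.
\end{lemma}

\begin{proof}
The condition is that $C_\zeta^{-1}S$ be regular at $\zeta$. In each degree in $Q$ it prescribes finitely many principal parts of $S$ in terms of the lower degrees. This proves the first two claims. For the third, use the decomposition of $\fS'$ to factor the given frame, degree by degree, as a normalized frame times an operator over $\fS$.
\end{proof}

The coefficients of $F$ are polynomials in those of $\bt$, and are integral for integral $\bt$. By density they are $p$-integral when $\bt$ has coefficients in $\K_+^\Z\otimes\Z_p$. By Lemma \ref{lattice} with $O=\Z_p$, the module $K\otimes\fS$ is the direct summand $h=1$ of $\mathbb L_0$. By \eqref{basis}, $F$ is a frame on the whole of $H$. Its normalization respects the summand $h=1$, by uniqueness. So for such $\bt$, the normalized frames of $(\T_\zeta)$ and of $(U\T_\zeta)$ are integral.

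\begin{lemma}\label{input}
There is such an input $\bt$ for which $\theta$ has no components of Chen--Ruan degree $0$ or $1$.
\end{lemma}

\begin{proof}
Suppose that these components vanish modulo $\Lambda_+^d$, and let $\vartheta$ be their part of degree $d$ in $Q$. We work modulo $\Lambda_+^{d+1}$. Let $H^{\ge2}\subset H_\X$ be the part of degree at least $2$.

If $\vartheta=0$, then $\sS_\theta^\circ$ preserves $H^{\ge2}$ and fixes $1$ modulo $H^{\ge2}$. Since $c_1=0$, the same holds for its conjugates in \eqref{Tz}. By Lemma \ref{frames} it holds for the normalized frame of $(\T_\zeta)$.

A nonzero $\vartheta$ affects only the lattice at $\zeta=1$. It adds $R(\vartheta*)R^{-1}/\varpi$ to the frame, where $R=R_1|_{w=0}$ and $*$ now denotes the Chen--Ruan product. We have $R(\vartheta*R^{-1}1)=b\vartheta$, where $b=\exp\sum_{\rm roots}\alpha s_1(\xi)$ is a unit of $K$. So the integrality of the frame, applied to $1$ modulo $H^{\ge2}$, shows that $\vartheta$ has coefficients in $K$.

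The point $J(0,\bt)_0$ lies in $z\T$, as for any overruled cone. It follows that adding to $\bt$ a term of degree $d$ in $Q$, with value $t'$ at $\tau=0$ and $h=1$, adds $b^{-1}t'$ to $\theta$. Take $t'=-b\vartheta$ and proceed by induction on $d$.
\end{proof}

\subsection{Averaging}
Fix $\bt$ as in Lemma \ref{input}. Put $\theta^s=s^{\deg-1}\theta$, and rescale $\theta_0$ in the same way in the definition of $\sS^\circ$. Let $S_s$ be the normalized frame of the lattices
\[
\widetilde R_\zeta(s)\,m^{\deg}\,\sS^\circ_{\theta^s(Q^m)}(Q^m,m^2w)\,H_\X[[w]].
\]
At $s=1$ it is the integral frame $S$ of the theorem.

By the dimension axiom, $\gamma^{\deg}\sS_\theta(Q,\gamma z)\gamma^{-\deg}=\sS_{\theta^\gamma}(Q,z)$. Consider the substitution $q\mapsto q^\gamma$ combined with conjugation by $\gamma^{\deg}$. It fixes the family $P_\zeta$, because $\mu_\alpha(\Z_p\setminus m\Z_p)=0$. It therefore turns $\widetilde R(1)$ into $\widetilde R(\gamma)$. It also preserves the normalization of frames. Hence
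\[
S_\gamma(q)=\gamma^{\deg}S(q^\gamma)\gamma^{-\deg}.
\]

In $\widetilde R_\zeta(s)^{\pm1}$ and in $\sS^\circ_{\theta^s}$, the coefficient of $s^j$ raises the degree by at least $j$. By Lemma \ref{frames}, the same is true of $S_s$. So $S_s$ is a polynomial in $s$ of degree at most $\dim\X<p-1$, and its average over $s=\gamma$ is its value at $s=0$. Thus the integral operator $\overline S$ is the normalized frame of the lattices
\begin{equation}\label{pure}
\widetilde R_\zeta(0)\,\sS_0(Q^m,mw)\,H_\X[[w]].
\end{equation}
Here we used $m^{\deg}\sS_0(Q,z)m^{-\deg}=\sS_0(Q,z/m)$.

At $\zeta=1$ we have $\overline S=\widetilde R_1(0)\sS_0(Q,w)\widetilde R_1(0)^{-1}V$ with $V$ regular. By Lemma \ref{frames}, $V-1$ strictly raises the degree. Both $V^\natural$ and $\widetilde R_1(0)^\natural$ therefore have the value $1$ at $w=0$. This gives $\overline S{}^\natural|_{q=1}=\sS_0(Q,1)$. In the same way, $\overline S(q^p,Q^p)^\natural$ has the value $\sS_0(Q^p,p)$.

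\subsection{The Frobenius structure}
Let $\zeta\ne1$. The substitution $(q,Q)\mapsto(q^p,Q^p)$ turns the factor $\sS_0(Q^{m/p},mw/p)$ at $\zeta^p$ into the factor $\sS_0(Q^m,mw)$ at $\zeta$. On $\fb$ and $\mu_\alpha$, the operator $1-[p]$ is restriction to $\Z_p^\times$. Moreover $\mu_\alpha(\Z_p^\times)=0$. So at every $\zeta\ne1$ the ratio $\widetilde R(0)/[p]\widetilde R(0)$ is the expansion of
\[
\Gamma_{p,q}=\exp\Big(\sum_{j\ge2}(-1)^j\ch_j(T_\X)\int_{\Z_p^\times}\Li_{1-j}(q^u)\,d(e_{-j}\fb)\Big)
\prod_{\rm roots}\prod_{u\in\Z_p^\times}\Big(\frac{\varpi(e^{-\xi}q^u)}{\varpi(q)}\Big)^{d\mu_\alpha}.
\]
All the distributions in this formula are measures. For $u\in\Z_p^\times$ we have $\Li_{1-j}(q^u)\in(q-1)^{-j}\fS$ and $\varpi(q^u)/\varpi(q)\in\fS^\times$. Hence $\Gamma_{p,q}^\natural$ is a unit of $K\otimes\fS$.

The operator $(\overline S{}^{-1}\Gamma_{p,q}\overline S(q^p,Q^p))^\natural$ preserves $K\otimes\fS'[[Q]]$. By \eqref{pure} it is regular at every $\zeta\ne1$. It is regular at $1$ because each of its three factors is. By Weierstrass division it preserves $K\otimes\fS[[Q]]$. It is invertible, since it is so modulo $\Lambda_+$.

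It remains to evaluate $\Gamma_{p,q}^\natural$ at $q=1$. Let $\zeta_p(j)$ be the $p$-adic limit of the zeta values $(1-p^i)\zeta(-i)$, as $i\to-j$ through positive integers congruent to $-j$ modulo $p-1$. The moment formula gives $\int_{\Z_p^\times}u^{-j}d(e_{-j}\fb)=\zeta_p(j)$. So the first factor has the value
\[
\exp\sum_{\rm roots}\sum_{j\ge2}\frac{\zeta_p(j)}j\,\xi^j=\prod_{\rm roots}\big(-\Gamma_p(1-\xi)\big).
\]
This uses the Taylor series of $\log\Gamma_p$ \cite[Chapter 7]{Ro}, whose linear term drops out because $c_1=0$.

The second factor has the value $\prod_{\rm roots}\prod_{u\in\Z_p^\times}(u-\xi)^{d\mu_\alpha}$. The measure $\mu_\alpha$ is the limit of the counting measures on $\{1,\dots,n\}$ as $n\to-\alpha$. By the definition of $\Gamma_p$, this value equals
\[
(-1)^{\age}\prod_{\rm roots}\frac{\Gamma_p(1-\alpha-\xi)}{\Gamma_p(1-\xi)}
\]
up to a $(p-1)$-st root of unity. To determine that root of unity we reduce modulo $p$. Put $a=(p-1)\alpha$. For $0<c<p$, the mass $\mu_\alpha(c+p\Z_p)$ is $1-\alpha$ if $c\le a$, and $-\alpha$ otherwise. By Wilson's theorem, the constant term of the multiplicative integral is $(-1)^{\age}\prod a!$ modulo $p$. The displayed expression has the same residue, since $\Gamma_p(1-\alpha)/\Gamma_p(1)\equiv(-1)^aa!$ and $\sum a=(p-1)\age$ is even. So the root of unity is $1$, and $\Gamma_{p,q}^\natural|_{q=1}=\widehat\Gamma_p$. \qed

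\end{document}
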